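\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sone}{S^1}
\newcommand{\id}{\mathrm{id}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title[Morse--Smale approximation beyond the $C^1$ topology]{Morse--Smale approximation on non-orientable surfaces beyond the $C^1$ topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on any closed surface, orientable or not, a smooth vector field with non-degenerate zeros and divergence-free saddles is a limit of Morse--Smale vector fields in the $C^r$ topology, for every $r<2$. This follows from a connecting lemma for generalised interval exchange transformations with flips and gaps, which requires no arithmetic, ergodic or orientability assumption. The proof combines a one-sided Rauzy induction with perturbations that change the width of a tower while leaving the derivatives along orbits almost unchanged.
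\end{abstract}

\maketitle

\section{Introduction.}

A \textit{generalised interval exchange transformation with flips} is a piecewise smooth bijection of the interval or of the circle which may reverse the orientation on some of its pieces. Such maps arise as first return maps of flows on non-orientable surfaces.

When there is no flip, the generic behaviour has long been understood from the topological point of view. Peixoto \cite{Pei} proved that Morse--Smale vector fields are $C^r$-dense on every closed orientable surface, for every $r$, and Liousse \cite{Lio} obtained the analogous statement for transversely affine foliations. Boulanger, Fougeron and Ghazouani \cite{BFG} exhibited a one-parameter family of affine interval exchanges in which this trivial behaviour has full measure. Peixoto's argument rests on monotonicity: if all orbits are pushed to the right, the displacements add up until two separatrices meet. A flip destroys this mechanism, since it turns an earlier push to the right into a push to the left.

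Whether Morse--Smale vector fields are $C^r$-dense on non-orientable surfaces is known as Peixoto's problem. The answer is positive for $r=1$, by Pugh's closing lemma \cite{Pugh}. It is positive for all $r$ in non-orientable genus at most $3$ \cite{Mar,Gut1}, where recurrence with flips cannot occur. Such recurrence does occur from genus $4$ on \cite{Gut2}. There, the results we know for $r>1$ need an assumption on the recurrent dynamics. Nogueira \cite{Nog} treated isometric exchanges with flips, and Gutierrez and Pires \cite{GP1,GP2} treated several classes of flows, notably those whose return map is eventually contracting.

This article goes past the $C^1$ topology with no assumption on the recurrent dynamics.

\begin{definition}
A vector field on a closed surface is \textit{Morse--Smale} if it has finitely many zeros and periodic orbits, all hyperbolic, if it has no saddle connection, and if every orbit converges to a zero or to a periodic orbit in each direction of time.
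\end{definition}

\begin{theorem}\label{thm:flows}
Let $V$ be a $C^\infty$ vector field on a closed surface, orientable or not. Assume that its zeros are non-degenerate and that its divergence vanishes at each saddle. Then for every $r<2$, $V$ is a $C^r$-limit of smooth Morse--Smale vector fields.
\end{theorem}

The hypothesis only concerns the linear part of $V$ at its zeros. It holds for instance when the orbits near each saddle are the level sets of a Morse function, which is the setting of \cite{GU}. The flow may have sinks, sources, wandering strips, and several invariant measures with Lyapunov exponents of both signs.

Theorem \ref{thm:flows} comes from two statements about maps of $\Sone=\R/\Z$. Arcs are open unless stated otherwise.

\begin{definition}
A \textit{generalised injection} (GI) is an injective map $T:D\to\Sone$, where $D\neq\Sone$ is a finite union of disjoint arcs, whose restriction to each arc extends to a $C^2$ diffeomorphism between closed intervals. These diffeomorphisms may reverse the orientation. A \textit{connection} is a finite orbit which starts in $\partial T(D)$ and ends in $\partial D$.
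\end{definition}

This class contains all affine and generalised interval exchanges, with or without flips, and the piecewise affine injections used in \cite{BFG}. A point $p$ is \textit{non-trivially recurrent} if it is not periodic and belongs to its own $\omega$-limit set.

\begin{theorem}\label{thm:maps}
Let $T$ be a GI and $r<2$. There are $C^\infty$ diffeomorphisms $\varphi$ of the circle, arbitrarily $C^r$-close to the identity, such that $\varphi\circ T$ has no non-trivially recurrent point.
\end{theorem}

\begin{theorem}[Connecting lemma]\label{thm:connect}
Let $T$ be a GI with a non-trivially recurrent point, let $P\subset\Sone$ be finite and let $r<2$. There are $C^\infty$ diffeomorphisms $\varphi$, arbitrarily $C^r$-close to the identity and fixing every point of $P$, such that $\varphi\circ T$ has all the connections of $T$ and at least one more.
\end{theorem}

We do not solve Peixoto's problem in full. The case $r\geq2$ remains open, and so does the case of saddles with non-zero divergence when $r>1$. Both restrictions enter through Proposition \ref{prop:realise}, where a Lipschitz bound on $\log|T'|$ is traded for smallness in a H\"older norm. Regularity $2$ is a natural threshold for closing arguments: Gutierrez \cite{Gut3} gave a counterexample to a $C^2$ closing lemma on the punctured torus.

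\subsection*{Outline of the paper.}
Section \ref{sec:gi} describes the recurrent sets of a GI. Sections \ref{sec:weights} and \ref{sec:induction} are independent of each other and provide the two tools below. They are combined in Section \ref{sec:connect} to prove Theorems \ref{thm:maps} and \ref{thm:connect}. Section \ref{sec:global} deals with flows.

\subsubsection*{Changing the width of a tower.}
Multiply the lengths of all the floors of a thin tower by a large factor. Each floor is still sent to the next one with the same derivative, so the new map is $C^{1+\alpha}$-close to the old one, whatever the flips. The first return map to the base, on the other hand, has changed by a definite amount. Prescribing derivatives and solving for lengths is the mechanism of Denjoy's counterexample, and of the affine motions of Marmi, Moussa and Yoccoz \cite{MMY}. We also borrow from Pugh \cite{Pugh} the idea of spreading a perturbation along a long piece of orbit.

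\subsubsection*{One-sided induction.}
The operation above creates a connection when the two intervals compared in a step of Rauzy induction \cite{Rau} have comparable lengths. There is one constraint, as the images must still tile the base. We therefore run the induction from one end of the base only, and keep at the other end a large interval which absorbs the error. If comparable lengths never occur, the winning intervals grow geometrically, and this leads to a contradiction or to a connection.

\section{Generalised injections and their recurrent sets.}\label{sec:gi}

\subsection{Separatrices and distortion.}
Let $T$ be a GI; its inverse is again a GI. An \textit{outgoing separatrix} is the forward orbit of a point of $\partial T(D)$, continued as long as it is defined. An \textit{incoming separatrix} is the backward orbit of a point of $\partial D$. The starting point is called the \textit{origin} of the separatrix. Let $d$ be twice the number of arcs of $D$, so that there are at most $d$ separatrices of each kind. A separatrix contains no periodic point, and a point lying on separatrices of both kinds lies on a connection.

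We say that $T^n$ is \textit{continuous} on an arc $J$ if each of $J,\dots,T^{n-1}J$ lies in an arc of $D$, and we use the same term for $T^{-n}$. Let $L$ be a Lipschitz constant for $f=\log|T'|$ on the arcs of $D$, and put $\Delta=e^{2L}$. If $T^n$ is continuous on $J$ and $\sum_{k<n}|T^kJ|\leq2$, then
\begin{equation}\label{eq:distortion}
|(T^n)'(u)|\leq\Delta\,|(T^n)'(v)|\qquad\text{for all }u,v\in J.
\end{equation}

Given an arc $I$, its \textit{cut points} are the points of $I$ whose forward orbit reaches $\partial D$ or an endpoint of $I$ before returning to $I$. There are at most $d+2$ of them. On an arc of $I$ without cut points, the first return map is either nowhere defined or a continuous iterate of $T$. The iterates of that arc before the return are pairwise disjoint.

\subsection{Recurrent sets.}
Let $p$ be non-trivially recurrent and let $\Lambda$ be its $\omega$-limit set. This is a perfect set in which the orbit of $p$ is dense. It is contained in $\overline D\cap\overline{T(D)}$ and is invariant under $T$ and $T^{-1}$ where these are defined. The next lemma is classical and uses no smoothness.

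\begin{lemma}\label{lem:basic}
The set $\Lambda$ contains no periodic point. Every arc which meets $\Lambda$ meets separatrices of both kinds.
\end{lemma}

\begin{proof}
Let $q\in\Lambda$ have period $n$. Take an arc $W\ni q$ so small that the arcs $T^jW$, $|j|\leq2n$, stay away from $p$, and a point $u\in W$ of the orbit of $p$. Since $T^{2n}$ is increasing near $q$, one of $T^{2n}u$, $T^{-2n}u$ lies between $q$ and $u$. So either the forward or the backward orbit of $u$ stays in $\bigcup_{|j|\leq 2n}T^jW$. Both are impossible.

Let $J$ be an arc meeting $\Lambda$. It contains two points $u$ and $T^nu$ of the orbit of $p$. If $J$ meets no incoming separatrix, all forward iterates are continuous on $J$. Then $W=\bigcup_{k\geq0}T^{kn}J$ is an arc, which $T^{2n}$ maps increasingly into itself. Each sequence $(T^{2nk+j}u)_k$ is therefore monotone in an arc, so $\Lambda$ is finite, which is absurd.

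If $J$ meets no outgoing separatrix, all backward iterates are continuous on $J$, because $J$ contains arbitrarily late points of the orbit of $p$. The same argument applies to $W=\bigcup_{k\geq 0}T^{-kn}J$.
\end{proof}

According to whether $\Lambda$ has interior, we now find either a free interval next to $\Lambda$, or a thin tower of definite total length.

\begin{lemma}\label{lem:gap}
Assume that $\Lambda$ has empty interior and let $P$ be finite. There are an arc $G=(e',e)$ and a point $b>e$ such that
\begin{itemize}
\item $G$ meets no separatrix, and $\Lambda$ accumulates on $e$ from the right;
\item $[e',b]$ lies in $D\cap T(D)$, avoids $P$ and contains no periodic point.
\end{itemize}
\end{lemma}

\begin{proof}
A \textit{gap} is a component of $\Sone\setminus\Lambda$; there are infinitely many. Call a gap \textit{special} if its closure meets $\partial D\cup\partial T(D)$. There are finitely many special gaps, and both $T$ and $T^{-1}$ map any other gap onto a gap. No cycle consists of non-special gaps, since their endpoints would be periodic points of $\Lambda$. Hence all but finitely many gaps have an infinite forward or backward orbit made of distinct non-special gaps. Such gaps contain no periodic point.

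Take such a gap $G_0$ whose closure avoids $P$, and let $e$ be its right endpoint. Separatrices of one kind do not meet $G_0$, and each separatrix of the other kind meets it at most once. So a small arc $G\subset G_0$ ending at $e$ meets no separatrix. As $\Lambda$ is perfect, it accumulates on $e$ from the right. For $b$ close to $e$, the arc $(e,b]$ avoids $P$ and the finitely many exceptional gaps.
\end{proof}

\begin{lemma}\label{lem:tower}
Assume that $\Lambda$ has non-empty interior. There is $m_1>0$ with the following property. For every $\delta>0$ and every finite set $P$, there are an arc $F\subset\Lambda\setminus P$ and integers $n_\pm\geq1$ such that
\begin{itemize}
\item $T^{n_++1}$ and $T^{-n_--1}$ are continuous on $F$, and the arcs $T^kF$, $-n_-\leq k\leq n_+$, are pairwise disjoint;
\item $\sum_{k=1}^{n_+}|T^kF|\geq m_1$ and $\sum_{k=1}^{n_-}|T^{-k}F|\geq m_1$;
\item every continuous iterate, forward or backward, of a subarc of $F$ has length at most $\delta$.
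\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic} and compactness, there is $N$ such that every arc of length $\delta$ contained in $\Lambda$ meets separatrices of both kinds within $N$ steps of their origins. If $J\subset\Lambda$ and $T^k$ is continuous on $J$ with $|k|>N$, it follows that $|T^kJ|\leq\delta$. The derivatives of the first $N$ iterates are bounded. So all continuous iterates of a short enough arc of $\Lambda$ have length at most $\delta$.

Take a very short arc $I\subset\Lambda$ whose endpoints are not on the orbit of $p$, and cut it at its cut points. Each of the at most $d+3$ pieces meets the orbit of $p$, and hence returns. The iterates of the pieces before their return form finitely many arcs, whose union is dense in $\Lambda$. One piece therefore has iterates of total length at least $|\Lambda|/(d+3)$, and these iterates are as short as we wish. Choose for $F$ one of them which avoids $P$ and lies in the middle third of the tower, measured by length. Then $m_1=|\Lambda|/(4(d+3))$ is suitable.
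\end{proof}

By \eqref{eq:distortion}, every arc $J\subset F$ satisfies
\begin{equation}\label{eq:mass}
\sum_{k=1}^{n_\pm}|T^{\pm k}J|\geq\frac{m_1}{\Delta}\,\frac{|J|}{|F|}.
\end{equation}

\section{Perturbations by weights.}\label{sec:weights}

Fix a GI $T$, an exponent $0<\alpha<1$, and a finite set $P$ containing $\partial D$, $\partial T(D)$ and all the connections of $T$. In this section $I=(a,z)$ is an arc contained in $D\cap T(D)$ and disjoint from $P$.

\subsection{Weights and their realisation.}

\begin{definition}
A \textit{weight over $I$} is a pair $(c,g)$, where $c:\Sone\to(0,\infty)$ is measurable with $\log c$ bounded, and $g:D\to\R$ is continuous and tends to $0$ at $\partial D$. We require
$$c(Tu)=c(u)\,e^{g(u)}\qquad\text{whenever }u\in D\text{ and }Tu\notin I.$$
Its \textit{arrival density} is the function $c^-$ on $I$ given by $c^-(Tu)=c(u)e^{g(u)}$. Its \textit{cost} is $\|c-1\|_{L^1}+\|g\|_{C^\alpha}$. The weight is \textit{balanced} if $\int_Ic^-=\int_Ic$. In that case we define a homeomorphism $\psi$ of the circle, equal to the identity outside $I$, by
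$$\int_{\psi(u)}^zc=\int_u^zc^-\qquad(u\in I).$$
\end{definition}

The product $(c_1c_2,g_1+g_2)$ of two weights is a weight, with arrival density $c_1^-c_2^-$. The homeomorphism $\psi$ may move points across most of $I$. The next proposition shows that, up to conjugacy, it is nevertheless a small perturbation.

\begin{proposition}\label{prop:realise}
For all $K\geq1$ and $\varepsilon>0$ there is $\tau>0$, independent of $I$, with the following property. Let $(c,g)$ be a balanced weight with $K^{-1}\leq c\leq K$ and cost at most $\tau$. Then there is a $C^{1+\alpha}$ diffeomorphism $\varphi$, fixing $P$ pointwise and with $\|\varphi-\id\|_{C^{1+\alpha}}\leq\varepsilon$, such that $\varphi\circ T$ is conjugate to $\psi\circ T$ by a homeomorphism fixing $P$ pointwise.
\end{proposition}

\begin{proof}
Let $h(u)=\int_0^uc\big/\int_0^1c$. This is a $K^2$-bi-Lipschitz homeomorphism of the circle, with $\|h-\id\|_\infty=O(\tau)$. For almost every $u\in D$ we have $c(\psi Tu)\,\psi'(Tu)=c(u)e^{g(u)}$, whether or not $Tu$ lies in $I$. The map $\widetilde T=h\psi Th^{-1}$ is Lipschitz on each arc of $h(D)$, and the chain rule gives
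$$\widetilde T'(hu)=T'(u)\,e^{g(u)}$$
almost everywhere. The right-hand side is continuous, so $\widetilde T$ is $C^1$ and the formula holds everywhere.

Let $P'=P\cup T^{-1}P$. Choose a smooth diffeomorphism $k$ which is a translation near each point of $h(P')$, sends $h(q)$ to $q$ for all $q\in P'$, and satisfies $\|k-\id\|_{C^2}=O(\tau)$. Put $H=kh$ and $\widehat T=H\psi TH^{-1}$. Both $H$ and $\psi$ fix $P$, so $\widehat T$ maps each arc of $D$ onto the same arc as $T$ does. On such an arc,
$$\log|\widehat T'|-f=(f\circ H^{-1}-f)+g\circ H^{-1}+\log k'\circ\widetilde T\circ k^{-1}-\log k'\circ k^{-1}.$$
The first term is $O(\tau)$ uniformly, and its Lipschitz constant is bounded in terms of $K$ and $L$. By interpolation its $C^\alpha$ norm is $O(\tau^{1-\alpha})$. The other three terms have $C^\alpha$ norm $O(\tau)$. All four vanish at the endpoints of the arc.

Define $\varphi=\widehat T\,T^{-1}$ on $T(D)$, and $\varphi=\id$ elsewhere. Then $\varphi$ fixes the points of $\partial T(D)$ and has derivative $1$ there. It is therefore a $C^{1+\alpha}$ diffeomorphism with $\|\varphi-\id\|_{C^{1+\alpha}}=O(\tau^{1-\alpha})$, and $\varphi T=\widehat T$. Finally $\varphi$ fixes $P$, because $H$ fixes $P'$.
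\end{proof}

\subsection{Tapering along a tower.}
A \textit{profile of size at most $M$} on an arc $J$ is a function which vanishes at the endpoints of $J$ and is $M/|J|$-Lipschitz.

\begin{lemma}\label{lem:taper}
Let $J\subset I$ be an arc, $\chi$ a profile of size at most $M$ on $J$, and $0<\delta\leq m$. Assume that $T^n$ is continuous on $J$ and that $TJ,\dots,T^{n-1}J$ avoid $I$. Assume also that $J,\dots,T^{n-1}J$ have lengths at most $\delta$ and total length at least $m$. Then there is a weight with $|\log c|\leq\sup|\chi|$ such that
$$c=e^\chi\text{ on }J,\qquad c=1\text{ on }I\setminus J,\qquad c^-=1,$$
and whose cost is $O_M(m+\delta^{1-\alpha}/m)$. The same statement holds with $T$ replaced by $T^{-1}$ and the roles of $c$ and $c^-$ exchanged.
\end{lemma}

\begin{proof}
The arcs $J_k=T^kJ$, $0\leq k<n$, are pairwise disjoint. Decreasing $n$, we may assume that their total length $\ell$ lies in $[m,2m]$. Let $s_k=1-\ell^{-1}\sum_{j<k}|J_j|$, so that $s_0=1$ and $s_n=0$. On $J_k$ put
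$$c=\exp(s_k\,\chi\circ T^{-k}),\qquad g=(s_{k+1}-s_k)\,\chi\circ T^{-k},$$
and put $c=1$, $g=0$ elsewhere. This is a weight with the required values on $I$, and $\|c-1\|_{L^1}\leq2me^M$. By \eqref{eq:distortion}, $g$ is $\Delta M/m$-Lipschitz, and $|g|\leq\delta M/m$. Hence $\|g\|_{C^\alpha}=O(M\delta^{1-\alpha}/m)$.

The notion of weight is symmetric under time reversal, which replaces $c$ by $c^-$ on $I$ and $g$ by $-g\circ T^{-1}$. This gives the last assertion.
\end{proof}

The cost can be made arbitrarily small by choosing first $m$ and then $\delta$.

\section{A one-sided Rauzy induction.}\label{sec:induction}

We keep $T$ and $P$ as in Section \ref{sec:weights}. All arcs $I=(a,z)$ of this section lie in a fixed closed arc, which is contained in $D\cap T(D)$, avoids $P$ and contains no periodic point.

\subsection{Admissible arcs and their tubes.}
The \textit{entry} of a separatrix in $I$ is its first point in $I$, starting from its origin. Its \textit{initial segment} runs from the origin to the entry, and is the whole separatrix if there is no entry. Let $E(I)$ be the union of the initial segments. It grows when $I$ shrinks.

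An endpoint of $I$ is \textit{exact} if it belongs to $E(I)$. The endpoint $a$ is \textit{shielded} by an arc $G\ni a$ if $G\cap E(I)=\emptyset$.

\begin{definition}
The arc $I=(a,z)$ is \textit{admissible} if it contains entries of both kinds, $z$ is exact, and $a$ is exact or shielded. We denote by $x$ the outgoing entry closest to $z$ and by $y$ the incoming entry closest to $z$, and we put
$$X=(y,z),\qquad Y=(x,z).$$
\end{definition}

We have $x\neq y$, since $I$ meets no connection. The initial segments do not meet $I$ before their entries. This gives the following criterion, valid for any arc $I$ as above.
\begin{equation}\label{eq:criterion}
\begin{minipage}{0.8\textwidth}
\textit{If a homeomorphism $\psi$ supported in $I$ sends an outgoing entry to an incoming entry, then $\psi\circ T$ has all the connections of $T$ and a new one.}
\end{minipage}
\end{equation}

The \textit{tube} of $X$ is the sequence of its \textit{floors} $X_k=T^kX$, $k\geq0$. It is stopped at the first time $N\geq1$ at which $X_N$ meets $I$, or at the first floor disjoint from $D$, and it may be infinite. The tube of $Y$ is defined in the same way with $T^{-1}$. Every statement below about $X$ has a counterpart for $Y$, obtained by reversing time.

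\begin{lemma}\label{lem:tube}
Let $I$ be admissible. Each floor of the tube of $X$ is a continuous iterate of $X$, and the floors preceding the return are pairwise disjoint. If the tube returns, one of the following holds.
\begin{itemize}
\item[(a)] $X_N$ is a component of $I\setminus\{\text{outgoing entries}\}$, different from $Y$, and its endpoints lie in $E(I)$.
\item[(b)] The endpoint $a$ is shielded by an arc $G$, and $G\subset X_N$.
\end{itemize}
\end{lemma}

\begin{proof}
If a floor preceding the return contained a point of $\partial D$, the corresponding point of $X$ would be an incoming entry. So the iterates are continuous. Disjointness follows from the injectivity of $T$.

Assume that the tube returns, and follow an endpoint of $X$ along it. This endpoint starts in $E(I)$. While it lies on an incoming initial segment, it moves towards the origin, and so stays outside $I$. When it reaches $\partial D$, it is followed by the origin of an outgoing separatrix. On an outgoing initial segment, it cannot reach the entry before time $N$, because $X_1,\dots,X_{N-1}$ avoid the open arc $I$. Hence the endpoints of $X_N$ lie in $E(I)$, and those which lie in $I$ are outgoing entries.

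The arc $X_N$ contains no point of an outgoing initial segment, since the $N$-th preimage of such a point would be an earlier visit to $I$. Nor does it contain a point of an incoming initial segment lying outside $I$, since its $N$-th preimage would be an incoming entry inside $X$. In particular $X_N$ contains no exact endpoint of $I$.

If $X_N\not\subset I$, then $a\in X_N$ and $a$ is shielded. The endpoints of $X_N$ are not in $G$, so (b) holds. If $X_N\subset I$, it only remains to exclude $X_N=Y$.

Suppose that $T^N$ maps $(y,z)$ onto $(x,z)$. If it reverses the orientation, it has a fixed point in $I$, which is excluded. If it preserves the orientation, the endpoint $z$ comes back to itself along the tube. Then either $z$ is periodic, or it passes through $\partial D$ on the way and lies on a connection. Both are excluded.
\end{proof}

\subsection{The induction.}
A \textit{step} of the induction replaces $I$ by $(a,z')$, where $z'=\max(x,y)$. The new endpoint $z'$ is exact. The separatrix through $z'$ is continued to its next visit, and all other entries are unchanged.

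Consider a sequence of admissible arcs produced by the induction, with $a$ always exact or always shielded by the same arc $G$. We assume that there is $0<\kappa\leq1/3$ such that, for each of these arcs,
\begin{equation}\label{eq:kappa}
|T^{-N}G|\geq\kappa|X|\quad\text{if the tube of $X$ is of type (b), and likewise for $Y$.}
\end{equation}
Put $C=100\,d\Delta/\kappa$. An admissible arc is a \textit{tie} if $C^{-1}\leq|X|/|Y|\leq C$. A \textit{run} is a maximal block of consecutive arcs with $|X|>C|Y|$, or with $|Y|>C|X|$. Its \textit{width} is the value of $\max(|X|,|Y|)$ at its first arc.

\begin{proposition}\label{prop:runs}
Assume that the sequence contains no tie. Consider a run with $|X|>C|Y|$, with first arc $I=(a,z_0)$, and let $X=(y,z_0)$ refer to this first arc. Let $z_1>z_2>\cdots$ be the endpoints produced by its steps within the sequence.
\begin{enumerate}
\item The points $z_j$ lie in an arc $X^\circ\subset X$ which ends at $z_0$ and contains no cut point of $I$. If there are more than $d$ of them, the first return map $R:X^\circ\to I$ is increasing and satisfies $R(v)<v$. In that case the points $z_j$ on a given separatrix are consecutive $R$-iterates of its entry in $I$.
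\item The run is finite.
\item If the run has width $w$ and is followed by another arc, then $\min(|X|,|Y|)\geq\kappa w$ at that arc. In particular the next run has width at least $2w$.
\end{enumerate}
\end{proposition}

\begin{proof}
During the run the point $y$ does not change, and the $z_j$ lie on outgoing separatrices.

(1) If the tube of $X$ is not of type (b), take $X^\circ=X$. Suppose it is of type (b). No $z_j$ lies in $T^{-N}G$, for otherwise $G$ would meet $E((a,z_j))$. No step jumps over $T^{-N}G$, because steps are shorter than $|X|/C<\kappa|X|$. So all the $z_j$ lie between $T^{-N}G$ and $z_0$. A cut point leading to the exact endpoint $z_0$ is an incoming entry, so the only cut point in $X$ is $T^{-N}a$. We take $X^\circ=(T^{-N}a,z_0)$.

If there are more than $d$ points $z_j$, two of them lie on the same separatrix. Its visits to $I$ up to the second of them all lie in $X^\circ$, so $R(X^\circ)$ meets $X^\circ$. As $R$ has no fixed point, it is increasing and $R(v)-v$ has constant sign. The $z_j$ decrease, so this sign is negative. The last assertion of (1) follows.

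(2) An infinite run would give an $R$-orbit decreasing to a limit. This limit cannot lie in $X^\circ$, where it would be a periodic point. In type (b) it does lie in $X^\circ$. In type (a) the limit would be $y$, and $y$ would then be an endpoint of $X_N$. It would be an entry of both kinds, which is impossible.

(3) Let $z_\ell$ be the last endpoint produced by the run and let $\zeta=z_\ell-y$. We must show that $\zeta\geq\kappa|X|$. In type (b) this holds because $(y,z_\ell)$ contains $T^{-N}G$. If $\ell\leq d$, then $\zeta\geq(1-1/C)^d|X|\geq|X|/2$.

There remains type (a) with $\ell>d$. Put $u_0=z_0$, let $u_1$ be the right endpoint of $X_N$, and let $u_{i+1}=R(u_i)$ as long as $u_i\in X$. By Lemma \ref{lem:tube}, $u_1$ is an outgoing entry in $X$, and all outgoing entries in $X$ lie in $[u_1,u_0)$. Each interval $[u_{i+1},u_i)$ thus contains at most $d$ of the points $z_j$.

Let $u_k$ be the last $u_i$ in $X$. At most $2d$ steps lead from $u_{k-1}$ to $z_\ell$, and each removes a proportion at most $1/C$ of what remains of $X$. Therefore
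$$u_{k-1}-y\leq2\zeta,\qquad u_{k-1}-u_k\leq2d\zeta/C.$$
The arc $(a,z_\ell)$ is not a tie and does not belong to the run. So its outgoing entries are at distance more than $C\zeta$ from $z_\ell$. The point $u_{k+1}$ is one of these entries, or else lies to the left of them. Since $z_\ell\leq u_k$, we get $u_k-u_{k+1}\geq C\zeta$.

The mean derivative of $R$ on $[u_k,u_{k-1}]$ is thus at least $C^2/2d$. By \eqref{eq:distortion}, $R'\geq2$ on all of $X$. Hence $z_0-u_k\leq2(u_{k-1}-u_k)\leq\zeta$, and $|X|\leq3\zeta$.

Finally, the next run has width at least $C\kappa w\geq2w$.
\end{proof}

\section{Creating a connection.}\label{sec:connect}

We now prove Theorem \ref{thm:connect}. Choose $0<\alpha<1$ with $r<1+\alpha$, and enlarge $P$ so that it contains $\partial D$, $\partial T(D)$ and all the connections of $T$. It is enough to establish the following statement.

\begin{proposition}\label{prop:main}
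Assume that $T$ has a non-trivially recurrent point. There is $K\geq1$ such that for every $\tau>0$ there is a balanced weight, with $K^{-1}\leq c\leq K$ and cost at most $\tau$, for which $\psi\circ T$ has a new connection.
\end{proposition}

Indeed, Proposition \ref{prop:realise} then gives a $C^{1+\alpha}$ diffeomorphism $\varphi$, close to the identity and fixing $P$, such that $\varphi T$ has a new connection. We can approximate $\varphi$ in the $C^r$ topology by smooth diffeomorphisms. After a small correction, these agree with $\varphi$ on $P$ and on the finitely many points used by the new connection.

\subsection{Resolving a tie.}
For an arc $J$, let $\chi_J$ be the function $\sin\pi t$ in the affine coordinate $t\in(0,1)$ on $J$. The mean of $e^{s\chi_J}$ increases from $0$ to $\infty$ as $s$ runs over $\R$. Let $s_0$ be such that this mean takes every value in $[C^{-1},C]$ for $|s|\leq s_0$.

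Given $0<\delta\leq m$, we call a tube \textit{thin} if all its floors have length at most $\delta$. We call it \textit{light} if their total length is at most $3m$. For a light tube of type (a) we put $X^*=X_N$. In all other cases we put $X^*=\emptyset$.

\begin{lemma}\label{lem:tie}
Let $I$ be a tie. Assume that the tube of $X$ is thin, and that it is not both light and of type (b). Then there is a weight $(c_1,g_1)$ with $|\log c_1|\leq s_0$ and cost $O(m+\delta^{1-\alpha}/m)$ such that
$$\int_Xc_1=\int_Yc_1^-,\qquad c_1=1\text{ on }I\setminus X,\qquad c_1^-=1\text{ on }I\setminus X^*.$$
The symmetric statement holds for the tube of $Y$.
\end{lemma}

\begin{proof}
Choose $|s|\leq s_0$ such that $\chi=s\chi_X$ satisfies $\int_Xe^\chi=|Y|$. If the tube is not light, apply Lemma \ref{lem:taper}.

If it is light, put $g_1=0$, put $c_1=e^{\chi\circ T^{-k}}$ on each floor $X_k$ preceding the return, and put $c_1=1$ elsewhere. This weight has cost at most $3me^{s_0}$. Its arrival density differs from $1$ only on $X^*$, which is disjoint from $Y$ by Lemma \ref{lem:tube}. In both cases $\int_Yc_1^-=|Y|$.
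\end{proof}

This weight need not be balanced. Its \textit{defect} $\int_I(c_1^--c_1)$ has absolute value at most $e^{s_0}(|X|+|X^*|)$.

To correct it we use a \textit{reservoir}. This is an arc $A\subset I$, disjoint from $X\cup Y$, on which $c_1=1$, together with weights $(c_2,g_2)$ depending on a parameter $\sigma\in[-1,1]$ such that
$$c_2=e^{\sigma\chi_A}\text{ on }A,\qquad c_2=1\text{ on }I\setminus A,\qquad c_2^-=1.$$
If the defect is at most $|A|/4$ in absolute value, there is a $\sigma$ for which $\int_A(e^{\sigma\chi_A}-1)$ equals the defect. The product weight $(c,g)$ is then balanced and still satisfies $\int_Xc=\int_Yc^-$. This equality says that $\psi(x)=y$, so $\psi T$ has a new connection by \eqref{eq:criterion}.

\subsection{The case of a Cantor set.}
Assume that $\Lambda$ has empty interior. Take $G=(e',e)$ and $b$ from Lemma \ref{lem:gap}, and let $a$ be the midpoint of $G$. We are free to move $b$ closer to $e$.

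For $e<z\leq b$, the endpoint $a$ of $(a,z)$ is shielded by $G$. By Lemma \ref{lem:basic} this arc contains entries of both kinds. They lie in $[e,z)$, and the rightmost one is different from $e$. Let $z_0$ be the rightmost entry of $(a,b)$. Starting from $(a,z_0)$, the induction produces an infinite sequence of admissible arcs.

By \eqref{eq:distortion}, condition \eqref{eq:kappa} holds with $\kappa=\min(1/3,|G|/\Delta)$. This fixes $C$ and $s_0$, independently of $b$. By Proposition \ref{prop:runs} the sequence contains a tie, since otherwise the widths of the runs would be unbounded.

\begin{lemma}\label{lem:thin}
Let $\delta>0$. If $b$ is close enough to $e$, then at any such tie at least one of the two tubes is thin.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of ties with $|X|,|Y|\to0$, whose tubes have floors $T^kX$ and $T^{-l}Y$ longer than $\delta$. The times $k$ and $l$ tend to infinity, because the derivatives of $T^{\pm1}$ are bounded.

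The arc $X\cap Y$ fills a proportion at least $1/C$ of both $X$ and $Y$. By \eqref{eq:distortion}, the arcs $T^k(X\cap Y)$ and $T^{-l}(X\cap Y)$ have lengths at least $\delta/C\Delta$. Along a subsequence, all the arcs $T^k(X\cap Y)$ contain a fixed arc $U$. The arcs $T^{-1}U,\dots,T^{-k+1}U$ lie in distinct floors, and $k\to\infty$. So all the backward iterates of $U$ are pairwise disjoint, and their lengths tend to $0$. But \eqref{eq:distortion} shows that $|T^{-k-l}U|$ is bounded below, a contradiction.
\end{proof}

Let $\tau>0$. Choose $m$, and then $\delta<|G|$, so that the cost in Lemma \ref{lem:tie} is small compared with $\tau$. A thin tube is then not of type (b). For $b$ close to $e$, Lemma \ref{lem:thin} shows that Lemma \ref{lem:tie} applies to $X$ or to $Y$. The arcs $X$, $Y$, $X^*$, $Y^*$ lie in $[e,b]$, so the defect tends to $0$ as $b\to e$.

As a reservoir take $A=(a,e)$, with $c_2=e^{\sigma\chi_A}$ and $g_2=-\sigma\chi_A$ on $A$, and $c_2=1$, $g_2=0$ elsewhere. The arc $A$ is fixed, so this weight has cost $O(|\sigma|)$, and the required value of $\sigma$ tends to $0$ as $b\to e$. This proves Proposition \ref{prop:main} in this case, with $K=e^{s_0+1}$.

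\subsection{The locally dense case.}
Assume now that $\Lambda$ has non-empty interior, and let $m_1$ be given by Lemma \ref{lem:tower}. Put $\kappa=\min(1/3,\,m_1/10\Delta^3)$, which fixes $C$ and $s_0$. Then put
$$\eta=\min\Big(\frac{\kappa}{100},\ \frac1{100d},\ \frac{e^{-s_0}}{1000\,C}\Big).$$
All the profiles used below have size bounded in terms of these constants, and this determines $K$.

Given $\tau$, choose $m$ small, with $3\Delta m/m_1\leq e^{-s_0}/1000$. Then choose $\delta$ small, and take $F$ from Lemma \ref{lem:tower}. We identify $F$ with $(0,1)$ and measure lengths inside $F$ in this coordinate.

By \eqref{eq:mass}, Lemma \ref{lem:taper} applies to every arc $J\subset F$ of length at least $1/20$, with a cost as small as we wish. This has two consequences. Any such $J$ can serve as a reservoir. Moreover, let $\psi$ be a diffeomorphism compactly supported in $J$, with bounded $C^2$ and bi-Lipschitz norms in our coordinate. Then $\psi$ comes from a balanced weight of small cost: take $\chi=\log(\psi^{-1})'$.

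\vspace{2mm}
\noindent\textbf{Step 1: the separatrices advance by small steps.}
Suppose that some arc $I\subset F$ of length at least $1/5$ has all its entries at distance at least $\eta$ from its endpoints. There are entries of both kinds, by Lemma \ref{lem:basic}. A diffeomorphism $\psi$ as above, with bounds depending only on $\eta$, sends an outgoing entry to an incoming one, and we are done by \eqref{eq:criterion}. We may therefore assume that every such arc has an entry within $\eta$ of one of its endpoints.

We use repeatedly that an entry of an arc is also an entry of any subarc containing it. Suppose that for some $a_0\in[0.1,0.4]$, the arc $(a_0,0.6)$ has no entry within $\eta$ of $a_0$. The same is then true of $(a_0,b)$ for every $b\geq0.6$, so this arc has an entry within $\eta$ of $b$. If there is no such $a_0$, we reverse the coordinate on $F$. In both cases we obtain:
\begin{equation}\label{eq:sweep}
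\text{for all $a\in[0.4,0.5]$ and $z\in[0.6,0.9]$, the arc $(a,z)$ has an entry within $\eta$ of $z$.}
\end{equation}

\vspace{2mm}
\noindent\textbf{Step 2: setting up the induction.}
There are two possibilities.
\begin{itemize}
\item The arc $(0.4,0.75)$ has an entry in $(0.4,0.5]$. Call it $a$ and put $[b_-,b_+]=[0.6,0.75]$. Then $a$ is an exact endpoint of $(a,z)$ for all $z\in[b_-,b_+]$.
\item It has no such entry. Put $a=0.45$, $G=(0.4,0.5)$ and $[b_-,b_+]=[0.75,0.9]$. For $z\in[b_-,b_+]$, the arcs $(0.4,z)$ and $(a,z)$ have the same initial segments, and these avoid $G$. So $a$ is shielded by $G$.
\end{itemize}
Start the induction at the rightmost entry of $(a,b_+)$, and keep the arcs $(a,z)$ with $z\geq b_-$. They are admissible, and by \eqref{eq:sweep} they satisfy $\min(|X|,|Y|)\leq\eta$.

Let us check \eqref{eq:kappa}, measuring lengths on the circle for a moment. If the tube of $X$ is of type (b), then $T^{-N}G\subset F$, so $N>n_-$. The floors $X_{N-k}\supset T^{-k}G$, $1\leq k\leq n_-$, are disjoint. By \eqref{eq:distortion} and \eqref{eq:mass},
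$$1\geq\sum_{k=1}^{n_-}|X_{N-k}|\geq\frac{|X_N|}{\Delta|G|}\cdot\frac{m_1|G|}{\Delta|F|}.$$
Hence $|T^{-N}G|/|X|\geq|G|/(\Delta|X_N|)\geq m_1/10\Delta^3$. The same computation applies to $Y$.

\vspace{2mm}
\noindent\textbf{Step 3: a tie occurs.}
Suppose that one of these arcs is a tie, so that $|X|,|Y|\leq C\eta$. The tube of $X$ is thin, by the choice of $F$. If it is light and returns, then \eqref{eq:mass} applied to $X_N\cap F$ shows that this set has length at most $3\Delta m/m_1\leq e^{-s_0}/1000$. In particular a light tube is not of type (b).

Lemma \ref{lem:tie} thus applies, and the defect is at most $1/500$. The reservoir $A=(0.5,0.55)$ absorbs it, and we obtain a new connection.

\vspace{2mm}
\noindent\textbf{Step 4: no tie occurs.}
By Proposition \ref{prop:runs}, every run but the last has width at most $\eta/\kappa$, and these widths at least double from one run to the next. Together these runs move $z$ by at most $2\eta/\kappa\leq0.02$. So the last run moves $z$ across an arc $W$ of length at least $0.1$, by steps of length at most $\eta$. We treat the case where $|X|>C|Y|$ along this run; the other one follows by reversing time.

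Let $I=(a,z_0)$ be the first arc of the run, and let $R:X^\circ\to I$ be as in Proposition \ref{prop:runs}. The middle third $W'$ of $W$ contains more than $d$ of the points $z_j$. Hence some outgoing separatrix $\gamma$ has two consecutive visits $v>R(v)$ in $W'$. Its entry in $I$ lies in $[v,z_0)$.

Let $(\psi_t)_{0\leq t\leq1}$ be the flow of a non-negative vector field compactly supported in $W$, such that $\psi_1$ moves $W'$ entirely to its right. In the affine coordinate on $W$ this flow can be chosen once and for all. So every $\psi_t$ comes from a balanced weight of small cost. We claim that some $\psi_tT$ has a new connection.

Suppose not. Then for every $t$, the orbit of the origin of $\gamma$ under $\psi_tT$ avoids $\partial D$. By continuity and induction, its itinerary through the arcs of $D$ does not depend on $t$. For $t=1$, the first return map $\psi_1R$ sends $[v,z_0)$ into itself, and the orbit enters this interval. So the itinerary is eventually periodic, and the same holds for $t=0$.

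Consequently, for $T$ itself, there are a point $u\in\gamma\cap F$ and $n\geq1$ such that $u$ and $T^nu$ have the same infinite itinerary. Here we use that $\gamma$ visits $F$ infinitely often, or else take for $u$ any late point of $\gamma$: it is an interior point of $\Lambda$, being an iterate of $v$. We have $T^nu\neq u$, since $\gamma$ contains no periodic point. All forward iterates are continuous on the subarc of $D$ between $u$ and $T^nu$. This subarc meets $\Lambda$ and meets no incoming separatrix, contradicting Lemma \ref{lem:basic}.

This completes the proof of Proposition \ref{prop:main}, and hence of Theorem \ref{thm:connect}. \qed

\begin{proof}[Proof of Theorem \ref{thm:maps}]
If $\varphi$ is a smooth diffeomorphism, then $\varphi\circ T$ is a GI with the same domain as $T$, so it has at most $d$ connections. Apply Theorem \ref{thm:connect} as long as there is a non-trivially recurrent point. The process stops after at most $d$ perturbations, each of which is as small as we wish.
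\end{proof}

\section{The global picture for flows.}\label{sec:global}

Theorem \ref{thm:flows} is known on the torus and on the Klein bottle \cite{Pei,Mar}, so we exclude these two surfaces. We use the following classical facts about a smooth vector field with hyperbolic zeros on a closed surface, orientable or not. See \cite[Chapter 4]{PdM}, \cite{ABZ} and \cite{Gut1}.
\begin{itemize}
\item[(F1)] Every non-trivially recurrent orbit meets a smooth circle $\Sigma$ transverse to the field.
\item[(F2)] The domain of the first return map to $\Sigma$ is a finite union of arcs. It is not all of $\Sigma$, since the surface is neither a torus nor a Klein bottle. The endpoints of these arcs converge to saddles without meeting $\Sigma$ again. Each arc sweeps out a strip whose two sides are finite chains of pieces of separatrices.
\item[(F3)] If there is no non-trivial recurrence in either direction of time, every limit set is a zero, a periodic orbit, or a cycle of saddle connections towards which the orbit spirals.
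\item[(F4)] Kupka--Smale vector fields are $C^\infty$-dense, and a Kupka--Smale field without non-trivial recurrence is Morse--Smale.
\end{itemize}

\subsection{Removing recurrence.}
Let $V$ be as in Theorem \ref{thm:flows}, and let $1<r<2$. A small perturbation turns the zeros with purely imaginary eigenvalues into sinks.

At a saddle the eigenvalues are $\pm\lambda$, so there is no resonance of order two. In suitable coordinates, $V$ is thus linear up to terms of order three. Cutting off these terms in a disc of radius $\rho$ changes $V$ by $O(\rho)$ in the $C^2$ norm. We may therefore assume that $V$ is linear near each saddle.

Let $\mathcal L$ be the set of smooth vector fields which have the same zeros as $V$ and coincide with $V$ near them. For a field in $\mathcal L$, the passage near a saddle is the map $(u,1)\mapsto(1,u)$ in suitable coordinates. By (F2), the first return map to a transverse circle is then a GI.

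\begin{proposition}\label{prop:trivial}
The fields without non-trivial recurrence are $C^r$-dense in $\mathcal L$.
\end{proposition}

\begin{proof}
Suppose that a field of $\mathcal L$ has a non-trivially recurrent orbit, say in positive time. Take $\Sigma$ as in (F1), and let $T$ be the first return map. Let $P$ be the finite set of points where the saddle connections cross $\Sigma$, and take $\varphi$ from Theorem \ref{thm:connect}.

Insert an isotopy from the identity to $\varphi$ in a flow collar of $\Sigma$. This is a $C^r$-small perturbation within $\mathcal L$, and the new return map is $\varphi\circ T$. All saddle connections persist, because $\varphi$ fixes $P$, and by (F2) there is one more. The number of saddle connections is at most twice the number of saddles, so this can only be repeated finitely many times.
\end{proof}

\subsection{Stabilising the separatrices.}
What follows is Peixoto's argument, as presented in \cite{PdM}. We include it because on a non-orientable surface a cycle may follow both sides of the same saddle connection.

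Call a separatrix \textit{stabilised} if it converges to a sink, a source or a hyperbolic periodic orbit. This property persists under $C^1$-small perturbations.

\begin{proof}[Proof of Theorem \ref{thm:flows}]
Let $\mathcal U$ be a $C^r$-open neighbourhood of $V$ in $\mathcal L$. Choose $V_1\in\mathcal U$ with the largest possible number of stabilised separatrices. By Proposition \ref{prop:trivial}, we may assume that $V_1$ has no non-trivial recurrence. By maximality, no small perturbation within $\mathcal L$ stabilises a further separatrix. We show in three steps that all the separatrices of $V_1$ are stabilised.

Given a saddle connection $\gamma$ and one of its sides, the nearby orbits on that side follow a chain of separatrices. This chain either comes back to $\gamma$, on one side or the other, or ends with a separatrix which is not a saddle connection.

\vspace{2mm}
(1) \textit{No chain comes back.} Otherwise take a short transversal to $\gamma$, with a coordinate $u$ vanishing on $\gamma$ and positive on the chosen side. The first return of the positive side is a smooth map $R$ with $R(0)=0$ and $R'(0)\neq0$; the derivative may be negative. After a small perturbation preserving $\gamma$ we have $|R'(0)|\neq1$. Reversing time if necessary, we may assume that $|R'|\leq\theta<1$ near $0$.

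Now push by a small $t>0$ along the transversal. If $R'(0)>0$, the map $R+t$ sends $[0,t/(1-\theta)]$ into its positive part. If $R'(0)<0$, it sends $[0,t]$ into its positive part. In both cases it is a contraction, and its fixed point gives a hyperbolic attracting periodic orbit. The unstable separatrix which formed $\gamma$ now passes through $u=t$ and converges to this orbit. This contradicts maximality.

\vspace{2mm}
(2) \textit{A separatrix which is not a saddle connection is stabilised.} By (F3) and (1), its limit set is a sink, a source or a periodic orbit. Suppose this periodic orbit is not hyperbolic, and say the separatrix is unstable. Multiply the return map by a factor slightly smaller than $1$ near its fixed point. The orbit becomes hyperbolic and still attracts the separatrix, which contradicts maximality.

\vspace{2mm}
(3) \textit{There is no saddle connection.} Otherwise, by (1) and (2), some saddle connection is followed on one of its sides by a stabilised unstable separatrix. Pushing the connection slightly to that side sends it to the same attractor, which again contradicts maximality.

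\vspace{2mm}
Finally, let $V_2$ be a Kupka--Smale field very close to $V_1$. All its separatrices are stabilised. The closure of their union consists of the separatrices themselves, of zeros and of periodic orbits, so it contains no non-trivially recurrent point. By (F1), (F2) and Lemma \ref{lem:basic}, any non-trivially recurrent point would lie in this closure. Hence $V_2$ has none, and it is Morse--Smale by (F4).
\end{proof}

\begin{thebibliography}{MMY10}

\bibitem[ABZ96]{ABZ} S.~Aranson, G.~Belitsky and E.~Zhuzhoma. \textit{Introduction to the qualitative theory of dynamical systems on surfaces}. Translations of Mathematical Monographs 153, Amer. Math. Soc., 1996.

\bibitem[BFG20]{BFG} A.~Boulanger, C.~Fougeron and S.~Ghazouani. Cascades in the dynamics of affine interval exchange transformations. \textit{Ergodic Theory Dynam. Systems} 40 (2020), 2073--2097.

\bibitem[GP05]{GP1} C.~Gutierrez and B.~Pires. On Peixoto's conjecture for flows on non-orientable 2-manifolds. \textit{Proc. Amer. Math. Soc.} 133 (2005).

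\bibitem[GP09]{GP2} C.~Gutierrez and B.~Pires. On $C^r$-closing for flows on orientable and non-orientable 2-manifolds. \textit{Bull. Braz. Math. Soc.} 40 (2009).

\bibitem[GU23]{GU} S.~Ghazouani and C.~Ulcigrai. A priori bounds for GIETs, affine shadows and rigidity of foliations in genus two. \textit{Publ. Math. Inst. Hautes \'Etudes Sci.} 138 (2023).

\bibitem[Gut78a]{Gut1} C.~Gutierrez. Structural stability for flows on the torus with a cross-cap. \textit{Trans. Amer. Math. Soc.} 241 (1978).

\bibitem[Gut78b]{Gut2} C.~Gutierrez. Smooth nonorientable nontrivial recurrence on two-manifolds. \textit{J. Differential Equations} 29 (1978).

\bibitem[Gut87]{Gut3} C.~Gutierrez. A counter-example to a $C^2$ closing lemma. \textit{Ergodic Theory Dynam. Systems} 7 (1987).

\bibitem[Lio95]{Lio} I.~Liousse. Dynamique g\'en\'erique des feuilletages transversalement affines des surfaces. \textit{Bull. Soc. Math. France} 123 (1995).

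\bibitem[Mar69]{Mar} N.~Markley. The Poincar\'e--Bendixson theorem for the Klein bottle. \textit{Trans. Amer. Math. Soc.} 135 (1969).

\bibitem[MMY10]{MMY} S.~Marmi, P.~Moussa and J.-C.~Yoccoz. Affine interval exchange maps with a wandering interval. \textit{Proc. Lond. Math. Soc.} 100 (2010).

\bibitem[Nog89]{Nog} A.~Nogueira. Almost all interval exchange transformations with flips are nonergodic. \textit{Ergodic Theory Dynam. Systems} 9 (1989).

\bibitem[PdM82]{PdM} J.~Palis and W.~de Melo. \textit{Geometric theory of dynamical systems}. Springer, 1982.

\bibitem[Pei62]{Pei} M.~Peixoto. Structural stability on two-dimensional manifolds. \textit{Topology} 1 (1962).

\bibitem[Pug67]{Pugh} C.~Pugh. The closing lemma; An improved closing lemma and a general density theorem. \textit{Amer. J. Math.} 89 (1967).

\bibitem[Rau79]{Rau} G.~Rauzy. \'Echanges d'intervalles et transformations induites. \textit{Acta Arith.} 34 (1979).

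\end{thebibliography}

\end{document}
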